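\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bd}{\mathbf d}
\newcommand{\bi}{\mathbf i}
\newcommand{\bq}{\mathbf q}
\newcommand{\hR}{\widehat R}
\newcommand{\tz}{\widetilde\zeta}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
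\newcommand{\St}{\mathrm{St}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[Derivatives and symplectic periods]{Derivatives and symplectic periods: classification of the irreducible distinguished representations of $p$-adic general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all irreducible smooth representations of $\GL_{2n}$ over a non-Archimedean local field of characteristic not $2$ that carry a non-zero $\Sp_{2n}$-invariant linear form. The answer is an explicit system of inequalities on the Zelevinsky multisegment. It identifies these representations with the irreducible components of a graded commuting variety. We deduce that their Langlands multisegments are of Speh type, as expected by Mitra, Offen and Sayag.
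\end{abstract}
\maketitle

\section{Introduction}

Throughout, $F$ is a non-Archimedean local field of characteristic not $2$, and $G_n=\GL_n(F)$. A smooth representation of $G_{2n}$ is called \emph{distinguished} if it has a non-zero linear form invariant under $\Sp_{2n}(F)$. In this article we classify the irreducible distinguished representations.

The question goes back to Heumos and Rallis \cite{HR90}. They proved that on an irreducible representation such a form is unique up to a scalar, and that generic representations have none. The unitary case was settled by Offen and Sayag \cite{OS07,OS08}, the groups $G_4$ and $G_6$ by Mitra \cite{Mit14}, and ladder representations by Mitra, Offen and Sayag \cite{MOS17}. The last paper also shows that the Zelevinsky segments of a distinguished representation have even length. This condition is not sufficient, and to our knowledge no general criterion was known.

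\subsection{Two notions for even multisegments}\label{ss notions}

Let $\nu=|\det|_F$. Fix an irreducible cuspidal representation $\rho$ and put $\rho_i=\nu^i\rho$. We write $[a,b]$ for the segment $\{\rho_a,\ldots,\rho_b\}$, and $\langle\fm\rangle$ for the irreducible representation attached by Zelevinsky \cite{Ze80} to a multisegment $\fm$. Repeated segments count as different elements of $\fm$. Recall that $[a,b]$ \emph{precedes} $[a',b']$, written $[a,b]\prec[a',b']$, if $a<a'\le b+1\le b'$.

A segment $[a,b]$ is \emph{even} if $b-a+1$ is even, and its \emph{parity} is then $a \bmod 2$. A multisegment is even if all its segments are. For $k\in\Z$ put
\[ \fm_k=\{[a,b]\in\fm:\ a\le k\le b+1\}. \]
On $\fm_k$ the relation $\prec$ just says that $a<a'$ and $b<b'$, so it is a strict partial order. A subset $\fc\subset\fm_k$ is \emph{convex} if it contains every element of $\fm_k$ lying between two of its elements. Its \emph{width} $w(\fc)$ is the least number of chains needed to cover it. By Dilworth's theorem, this is also the largest number of pairwise unlinked segments in $\fc$. Let $p_0(\fc)$ and $p_1(\fc)$ be the numbers of segments in $\fc$ of parity $0$ and $1$.

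\begin{definition}
An even multisegment $\fm$ is \emph{balanced} if
\[ |p_0(\fc)-p_1(\fc)|\le w(\fc) \]
for every $k\in\Z$ and every convex subset $\fc$ of $\fm_k$.
\end{definition}

The second notion is geometric. For a finite-dimensional $\Z$-graded vector space $W$, let $\End^j(W)$ be the space of endomorphisms of degree $j$, and set
\[ Y(W)=\{(\alpha,x)\in\End^2(W)\times\End^{-1}(W):\ \alpha x=x\alpha\}. \]
For an even segment $\Delta=[a,b]$, let $M_\Delta$ be the cyclic graded $\C[\alpha]$-module with one basis vector in each of the degrees $a,a+2,\ldots,b-1$. For an even multisegment put $W_\fm=\bigoplus_{\Delta\in\fm}M_\Delta$. The underlying graded space $W$ depends only on the cuspidal support of $\fm$: the multiplicity of $\rho_j$ there is $\dim W_j+\dim W_{j-1}$. Let
\[ Y_\fm=\{(\alpha,x)\in Y(W):\ (W,\alpha)\cong W_\fm\}. \]
This is a vector bundle over an orbit, and $Y(W)$ is the disjoint union of finitely many $Y_\fm$.

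\subsection{Motivations from branching laws}

Derivatives turn questions about quotients of irreducible representations into combinatorics of multisegments. Chan \cite{Ch25} developed this for the simple quotients of Bernstein-Zelevinsky derivatives, and in \cite{Ch22} used it to solve the quotient branching law for $(G_{n+1},G_n)$. It is natural to ask for an equally complete answer for other multiplicity-free pairs.

For $(G_{2n},\Sp_{2n})$ the link with derivatives is very direct. Write $\Phi$ for the functor of symplectic coinvariants, and $E_i$ for the part of the Jacquet functor that removes $\rho_i$ on the left. The geometric lemma gives a formula of the shape
\begin{equation}\label{eq shape}
 \Phi(X\times\rho_i)\ \approx\ \Phi(E_{i+1}X)
\end{equation}
(Lemma \ref{lem basic}). We shall see that this formula alone determines $\Phi$ on irreducible representations.

\subsection{Main results}

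Every irreducible representation is a product of irreducible representations supported on distinct cuspidal lines, and it is distinguished exactly when each factor is (Lemma \ref{lem lines}). So it is enough to treat the line of $\rho$.

\begin{theorem}\label{thm main}
For a multisegment $\fm$ on the line of $\rho$, the following are equivalent:
\begin{enumerate}
\item $\langle\fm\rangle$ is distinguished;
\item $\fm$ is even and balanced;
\item $\fm$ is even and the closure of $Y_\fm$ is an irreducible component of $Y(W)$.
\end{enumerate}
\end{theorem}

Thus the irreducible distinguished representations with a given cuspidal support are in bijection with the irreducible components of $Y(W)$. For comparison, all irreducible representations with that support are indexed by the components of the commuting variety in degrees $(1,-1)$ \cite{Ze81}.

The second result gives the Langlands parameters. Let $\St(\fn)$ be the irreducible representation with Langlands multisegment $\fn$. The graded Jordan type of an operator of degree $-1$ is a multisegment, recording the degrees occupied by each Jordan block.

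\begin{theorem}[=Theorem \ref{thm speh}]
Suppose $\langle\fm\rangle$ is distinguished, and let $\fn$ be the graded Jordan type of $x$ for a general point $(\alpha,x)$ of $Y_\fm$. Then $\langle\fm\rangle\cong\St(\fn+\nu\fn)$.
\end{theorem}

Multisegments of the form $\fn+\nu\fn$ are said to be of \emph{Speh type}. Their necessity was expected in \cite{MOS17}, where it is reduced to a combinatorial hypothesis and proved when no segment is repeated.

We comment on the proof of Theorem \ref{thm main}. The implication (1)$\Rightarrow$(2) uses only derivatives and the geometric lemma. The implication (2)$\Rightarrow$(3) is linear algebra. For (3)$\Rightarrow$(1), we show that two solutions of (\ref{eq shape}) take the same values on irreducible representations. We then construct a second solution from sheaves on quiver spaces, and microlocalization produces a linear form from each component of $Y(W)$.

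\subsection{Remarks}

Several ideas are borrowed. The bound on repeated letters by the width (Lemma \ref{lem width}) is due to Gurevich \cite{Gu20}. The obstruction spaces of Section \ref{s commuting} are analogues of the $E$-invariant of Derksen and Fei \cite{DF15}. The comparison of lattices in Section \ref{s systems} combines reduction to codimension one, as in \cite{AJS94}, with an argument in the style of Ribet \cite{Ri76}. The map $\iota$ of Section \ref{s geometric} is a graded form of the slice predicted by relative Langlands duality \cite{BSV24}. A $K$-theoretic model for the Iwahori component of $C_c^\infty(G_{2n}/\Sp_{2n})$ has been given by Shtotland \cite{Sh}; we do not use it.

A Klyachko model of $\pi$ is a symplectic period on a Bernstein-Zelevinsky derivative of $\pi$. We treat only the purely symplectic model.

\subsection{Organization of this article}

Section \ref{s prelim} collects known results. Section \ref{s periods} relates symplectic periods to derivatives, and Section \ref{s necessity} proves (1)$\Rightarrow$(2). Section \ref{s commuting} proves (2)$\Rightarrow$(3). Sections \ref{s systems} and \ref{s geometric} prove (3)$\Rightarrow$(1). Section \ref{s langlands} computes the Langlands parameters, and Section \ref{s examples} contains examples.

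\subsection{Summary}

The proof is the following cycle of implications.
\[
\xymatrix@C=4em{
\text{distinguished}\ar@{=>}[r]^-{\text{Thm.\ \ref{thm necessity}}} & \text{even and balanced}\ar@{=>}[d]^{\text{Prop.\ \ref{prop no obstruction}, \ref{prop component}}}\\
N^{\mathrm{geo}}\otimes L_\fm\neq0\ar@{=>}[u]^{\text{Prop.\ \ref{prop unique}}} & \text{component of }Y(W)\ar@{=>}[l]_-{\text{Prop.\ \ref{prop microlocal}}}
}
\]

\section{Preliminaries}\label{s prelim}

\subsection{Notations}

Representations are smooth and complex. Parabolic induction and Jacquet functors are normalized and taken along block upper triangular subgroups. Let $n_\rho$ be such that $\rho$ is a representation of $G_{n_\rho}$. For a representation $\pi$ of $G_n$, let $\Phi(\pi)$ be the space of $\Sp_n(F)$-coinvariants if $n$ is even, and $0$ if $n$ is odd. The functor $\Phi$ is right exact, and $\pi$ is distinguished if and only if $\Phi(\pi)\neq0$. By \cite{HR90,OS08}, $\Phi$ vanishes on irreducible generic representations of $G_n$ for $n>0$. In particular $\Phi(\rho_i^{\times s})=0$ for $s>0$.

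Let $\beta_i(\fm)$ be the number of segments of $\fm$ that begin at $i$. We call $\Delta\in\fm$ \emph{minimal} if no segment of $\fm$ precedes it, \emph{maximal} if it precedes no segment of $\fm$, and \emph{extreme} if it is minimal or maximal.

\subsection{Zelevinsky classification}

We use the following facts from \cite{Ze80}. Order $\fm=\{\Delta_1,\ldots,\Delta_r\}$ so that no segment precedes an earlier one, for instance by increasing beginnings. The product
\[ \tz(\fm)=\langle\Delta_1\rangle\times\cdots\times\langle\Delta_r\rangle \]
is independent of this order, and $\langle\fm\rangle$ is its unique simple quotient. Its composition factors are the $\langle\fn\rangle$ with $\fn$ obtained from $\fm$ by intersection-union operations, and $\langle\fm\rangle$ occurs once. The representation $\langle\fm+\fn\rangle$ is a composition factor of $\langle\fm\rangle\times\langle\fn\rangle$. The non-zero Jacquet modules of $\langle[a,b]\rangle$ along maximal parabolic subgroups are the $\langle[a,c]\rangle\boxtimes\langle[c+1,b]\rangle$.

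A \emph{word} of $\pi$ is a sequence $(i_1,\ldots,i_r)$ such that $\rho_{i_1}\boxtimes\cdots\boxtimes\rho_{i_r}$ occurs in a Jacquet module of $\pi$. The words of a product are the shuffles of the words of its factors.

\subsection{$\rho$-derivatives}

Let $y$ be a formal coordinate on the unramified characters of $G_{n_\rho}$ near the trivial one. For a $\C[[y]]$-module $M$ of finite length, let $\rho_i(M)$ be $\rho_i\otimes M$ twisted by the universal character. This identifies such modules with the representations of finite length whose composition factors are all $\rho_i$.

Let $\pi$ have finite length. Take its Jacquet module for $G_{n_\rho}\times G_{n-n_\rho}$, and the summand on which the first factor has cuspidal support $\rho_i$. This summand is $\rho_i(E_i\pi)$, where $E_i\pi$ is a representation of $G_{n-n_\rho}$ with a commuting nilpotent operator $y$.

For $\pi=\langle\fm\rangle$, let $\varepsilon_i(\pi)$ be the largest $s$ such that some word of $\pi$ starts with $s$ letters $i$. The following are due to Jantzen and M\'inguez \cite{Ja07,Mi09}; see also \cite[Theorem 5.11]{LM16} and \cite[Section 3]{Ch25}.
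\begin{enumerate}
\item[(D1)] If $\varepsilon_i(\pi)>0$, then $\pi$ is a quotient of $\pi'\times\rho_i$ for some composition factor $\pi'$ of $E_i\pi$.
\item[(D2)] $\varepsilon_i(\pi)\ge\beta_i(\fm)-\beta_{i+1}(\fm)$.
\item[(D3)] Suppose $\beta_{i+1}(\fm)=0$, and let $s=\beta_i(\fm)$. The part of the Jacquet module of $\pi$ with cuspidal support $s\rho_i$ on the first factor is $\rho_i^{\times s}\boxtimes\langle\fm'\rangle$, where $\fm'$ is obtained by replacing each $[i,b]$ by $[i+1,b]$.
\end{enumerate}

\begin{lemma}[cf.\ \cite{Gu20}]\label{lem width}
If $\fm$ is a union of $w$ chains, then no word of $\langle\fm\rangle$ has $w+1$ consecutive equal letters.
\end{lemma}

\begin{proof}
The representation $\langle\fm\rangle$ is a composition factor of a product of $w$ ladder representations. Jacquet modules of ladders are sums of tensor products of ladders \cite{KL12}, so no word of a ladder has two consecutive equal letters. The lemma follows by shuffling.
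\end{proof}

\subsection{Geometric lemma for the symplectic group}

Let $\sigma$ be a representation of $G_{n_1}\times G_{n_2}$, with $n_1+n_2$ even. The orbits of the symplectic group on $n_1$-dimensional subspaces are indexed by the dimension $r$ of the radical, where $0\le r\le\min(n_1,n_2)$ and $r\equiv n_1 \bmod 2$. They give a filtration of the restriction of $\Ind\sigma$, natural in $\sigma$. Its layers are denoted $\Lambda_r$; the one with smallest $r$ is a subrepresentation and the one with largest $r$ is a quotient. By Shapiro's lemma and the standard computation of modulus characters \cite{Of06,Of17,MOS17},
\begin{equation}\label{eq geometric lemma}
 H_*(\Sp_{n_1+n_2},\Lambda_r)\cong H_*(G_r\times\Sp_{n_1-r}\times\Sp_{n_2-r},\ \sigma_r\otimes\nu^{-1}).
\end{equation}
Here $\sigma_r$ is the Jacquet module of $\sigma$ for $G_r\times G_{n_1-r}\times G_{n_2-r}\times G_r$, the group $G_r$ is embedded by $g\mapsto(g,1,1,{}^{\mathsf T}g^{-1})$, and $\nu^{-1}$ is a character of this $G_r$.

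Suppose $\sigma$ has finite length, and write the composition factors of $\sigma_r$ as $\tau\boxtimes\sigma'\boxtimes\sigma''\boxtimes\tau'$. Then (\ref{eq geometric lemma}) has two consequences.
\begin{enumerate}
\item[(G1)] If $\tau$ and $\nu\tau'$ never have the same cuspidal support, then $\Lambda_r$ has no homology in any degree.
\item[(G2)] If $\Phi(\sigma'')$ is always zero, then $\Phi(\Lambda_r)=0$.
\end{enumerate}
When (G1) applies to all $r>0$, we get $\Phi(\sigma_1\times\sigma_2)\cong\Phi(\sigma_1)\otimes\Phi(\sigma_2)$. In particular:

\begin{lemma}\label{lem lines}
If $\pi_1$ and $\pi_2$ are supported on disjoint sets of cuspidal lines, then $\Phi(\pi_1\times\pi_2)\cong\Phi(\pi_1)\otimes\Phi(\pi_2)$.
\end{lemma}

\section{Symplectic periods via derivatives}\label{s periods}

\subsection{The basic formula}

\begin{lemma}\label{lem basic}
For $X$ and $M$ of finite length there is a natural isomorphism
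\[ \Phi(X\times\rho_i(M))\cong M\otimes_{\C[[y]]}\Phi(E_{i+1}X). \]
\end{lemma}

\begin{proof}
The layers with $0<r<n_\rho$ do not contribute because $\rho$ is cuspidal, and the layer with $r=0$ has no coinvariants by (G2). Hence only the quotient layer $r=n_\rho$ remains. The contragredient of $g\mapsto\rho_i(M)({}^{\mathsf T}g^{-1})$ is $\rho_i(M^*)$. So the $G_r$-coinvariants in (\ref{eq geometric lemma}) are $M\otimes_{\C[[y]]}E_{i+1}X$.
\end{proof}

Combining this with (D1), we obtain:

\begin{corollary}\label{cor descent}
If $\pi$ is irreducible and distinguished and $\varepsilon_i(\pi)>0$, then some composition factor of $E_{i+1}E_i\pi$ is distinguished.
\end{corollary}

\subsection{Removing an extreme segment}

\begin{lemma}\label{lem removal}
Let $X$ be a subquotient of $\tz(\fn)$, and let $\Delta$ be a segment.
\begin{enumerate}
\item If no segment of $\fn$ precedes $\Delta$, then $\Phi(\langle\Delta\rangle\times X)\cong\Phi(\langle\Delta\rangle)\otimes\Phi(X)$.
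\item If $\Delta$ precedes no segment of $\fn$, then $\Phi(X\times\langle\Delta\rangle)\cong\Phi(X)\otimes\Phi(\langle\Delta\rangle)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We check (G1) for $r>0$ in case (1); case (2) is symmetric. Write $\Delta=[a,b]$. Then $\tau=\langle[a,c]\rangle$ with $a\le c\le b$, while the support of $\tau'$ is a union of final pieces of segments of $\fn$. Suppose this union is $[a-1,c-1]$. The piece containing $a-1$ comes from a segment $[a',b']$ with $a'\le a-1\le b'\le c-1$. This segment precedes $\Delta$, a contradiction.
\end{proof}

The next proposition contains the evenness result of \cite{MOS17}.

\begin{proposition}\label{prop heredity}
\begin{enumerate}
\item $\Phi(\tz(\fm))$ is one-dimensional if $\fm$ is even, and zero otherwise.
\item If $\langle\fm\rangle$ is distinguished, then $\fm$ is even, and $\langle\fc\rangle$ is distinguished for every convex subset $\fc$ of every $\fm_k$.
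\end{enumerate}
\end{proposition}

\begin{proof}
For $a<b$ there is an exact sequence
\[ 0\to\langle[a,a]+[a+1,b]\rangle\to\langle[a+1,b]\rangle\times\rho_a\to\langle[a,b]\rangle\to0. \]
Its first term is a quotient of $\rho_a\times\langle[a+1,b]\rangle$, so it is killed by $\Phi$ by Lemma \ref{lem removal}. Lemma \ref{lem basic} now gives $\Phi(\langle[a,b]\rangle)\cong\Phi(\langle[a+2,b]\rangle)$. This proves (1) for one segment, and Lemma \ref{lem removal} gives (1) in general. The evenness in (2) follows.

If $\Delta\in\fm$ is minimal, then $\langle\fm\rangle$ is a quotient of $\langle\Delta\rangle\times\langle\fm-\Delta\rangle$. If $\Delta$ is maximal, it is a quotient of the opposite product. In both cases Lemma \ref{lem removal} shows that $\langle\fm-\Delta\rangle$ is distinguished.

Finally, $\fc$ is reached from $\fm$ by deleting extreme segments one at a time. First delete the segments with $a>k$ in decreasing order of $a$, then those with $b<k-1$ in increasing order of $b$. This leaves $\fm_k$. After that, note that a convex subset containing all extreme elements of a finite poset is the whole poset.
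\end{proof}

\subsection{Lengthening segments}

\begin{lemma}\label{lem lengthen}
Let $\fn$ be even, with $\beta_{i+1}(\fn)=\beta_{i+2}(\fn)=0$. Suppose every segment of $\fn$ ends at $i+1$ or later, and those beginning at $i$ have length at least $4$. Let $\fn'$ be obtained by replacing each $[i,b]$ by $[i+2,b]$. If $\langle\fn'\rangle$ is distinguished, then so is $\langle\fn\rangle$.
\end{lemma}

\begin{proof}
Let $s=\beta_i(\fn)$. For a subquotient $X$ of $\tz(\fn)$, let $J(X)$ be the part of its Jacquet module with cuspidal support $s\rho_i$ on the first factor. Let $I(X)$ be the representation induced from $J(X)$ after exchanging the two factors. Second adjointness gives a natural map $I(X)\to X$, whose cokernel is killed by $J$.

An intersection-union operation changes the multiset of beginnings only by deleting a beginning of the form $b+1$, with $b$ an end. Hence every composition factor of $\tz(\fn)$ has $\beta_i=s$ and $\beta_{i+1}=0$, and by (D3) it is not killed by $J$. So $I(X)\to X$ is surjective. Putting $\Psi=\Phi\circ I$, we obtain a right exact functor with a natural surjection $\Psi(X)\to\Phi(X)$.

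Let $\fn^\circ$ be obtained from $\fn$ by replacing each $[i,b]$ by $[i+1,b]$. By (D3) and the usual geometric lemma,
\[ I(\langle\fn\rangle)=\langle\fn^\circ\rangle\times\rho_i^{\times s},\qquad I(\tz(\fn))=\tz(\fn^\circ)\times\rho_i^{\times s}. \]
By (G2), only the layer $r=sn_\rho$ contributes to $\Phi$ of these products. The relevant parts of the Jacquet modules of $\langle\fn^\circ\rangle$ and $\tz(\fn^\circ)$ are $\rho_{i+1}^{\times s}\boxtimes\langle\fn'\rangle$ and $\rho_{i+1}^{\times s}\boxtimes\tz(\fn')$. Therefore
\[ \Psi(\langle\fn\rangle)\cong\Phi(\langle\fn'\rangle),\qquad\Psi(\tz(\fn))\cong\Phi(\tz(\fn')). \]
By Proposition \ref{prop heredity}(1), the surjection $\Psi(\tz(\fn))\to\Phi(\tz(\fn))$ is an isomorphism.

Let $X$ be the kernel of $\tz(\fn)\to\langle\fn\rangle$, and suppose $\Phi(\langle\fn\rangle)=0$. Then $\Psi(X)\to\Phi(X)\to\Phi(\tz(\fn))$ is surjective, and hence so is $\Psi(X)\to\Psi(\tz(\fn))$. Thus $\Phi(\langle\fn'\rangle)\cong\Psi(\langle\fn\rangle)=0$.
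\end{proof}

\section{Distinguished multisegments are balanced}\label{s necessity}

\begin{theorem}\label{thm necessity}
If $\langle\fm\rangle$ is distinguished, then $\fm$ is even and balanced.
\end{theorem}

\begin{proof}
By Proposition \ref{prop heredity}, it suffices to assume $\fm=\fm_k$ and to prove that $p_t(\fm)-p_{1-t}(\fm)\le w(\fm)$ for $t=0,1$.

\medskip\noindent
\textbf{Step 1: Make the segments overlap.}
Replace each $[a,b]$ by $[a-2,b]$, treating one value of $a$ at a time in increasing order. Lemma \ref{lem lengthen} applies at each stage with $i=a-2$, since every end is at least $k-1\ge i+1$. So the result is distinguished. The partial order and the parities are unchanged. We may therefore assume that every segment contains $k-2$ and $k-1$. Choose $c\equiv t\bmod 2$ with $c+1\in\{k-2,k-1\}$.

\medskip\noindent
\textbf{Step 2: Move the excess to $c$.}
Call a multisegment \emph{centred} if all its segments contain $c+1$. This property is preserved by intersection-union operations. If $\fn$ is centred and $d_j$ is the multiplicity of $\rho_j$ in its support, then $\beta_j(\fn)=d_j-d_{j-1}$ for $j\le c+1$.

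Let $\fn$ be centred with $\langle\fn\rangle$ distinguished. Suppose $\beta_i(\fn)>\beta_{i+1}(\fn)$ for some $i<c$ with $i\equiv t \bmod 2$. By (D2) and Corollary \ref{cor descent}, the representation $E_{i+1}E_i\langle\fn\rangle$ has a distinguished composition factor $\langle\fn'\rangle$. It is a composition factor of $E_{i+1}E_i\tz(\fn)$ and $i+2\le c$, so $\fn'$ is centred. Its beginnings are those of $\fn$ with one $i$ replaced by $i+2$. In particular $p_0$ and $p_1$ are unchanged.

Start from $\fm$ and repeat this as long as possible. We arrive at $\fn$ with $\beta_i(\fn)\le\beta_{i+1}(\fn)$ for all $i<c$ with $i\equiv t \bmod 2$. Summing over $i\le c$ with $i\equiv t \bmod 2$ gives
\[ \beta_c(\fn)-\beta_{c+1}(\fn)\ge p_t(\fm)-p_{1-t}(\fm). \]

\medskip\noindent
\textbf{Step 3: Compare with the width.}
By (D2), some word of $\langle\fn\rangle$ starts with at least $p_t(\fm)-p_{1-t}(\fm)$ letters $c$. Every word of $\langle\fn\rangle$ is a final part of a word of $\langle\fm\rangle$. Lemma \ref{lem width} gives the inequality.
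\end{proof}

\section{Balanced multisegments and the commuting variety}\label{s commuting}

\subsection{Graded modules}

Let $\mathcal A$ be the category of finite-dimensional graded $\C[\alpha]$-modules, with $\deg\alpha=2$. It is hereditary, and its indecomposable objects are the $M_\Delta$. Write $M(j)$ for the shift with $M(j)_i=M_{i+j}$. There is a functorial duality
\begin{equation}\label{eq serre}
 \Ext^1(M,M')\cong\Hom(M',M(-2))^*,
\end{equation}
because $\Ext^1(M,M')$ is the cokernel of $[\alpha,\cdot\,]$ from linear maps of degree $0$ to linear maps of degree $2$. The following are checked directly.
\begin{enumerate}
\item[(H1)] $\Hom(M_{[a,b]},M_{[a',b']})\ne0$ if and only if the parities agree and $a'\le a<b'\le b$.
\item[(H2)] $\Hom(M_{\Delta'},M_\Delta(-1))\neq0$ if and only if $\Delta\prec\Delta'$ and the parities differ.
\item[(H3)] $\Hom(M_{\Delta'},M_\Delta(-2))\neq0$ if and only if $\Delta\prec\Delta'$ and the parities agree. By (\ref{eq serre}), this is also the condition for $\Ext^1(M_\Delta,M_{\Delta'})\ne0$.
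\end{enumerate}
Each of these non-zero $\Hom$ spaces is spanned by the map that sends basis vectors to basis vectors or to zero. A composite of two such maps is the spanning map of its $\Hom$ space whenever that space is non-zero.

\subsection{Obstructions}

Let $\fm$ be even, and write $W_\fm=W^0\oplus W^1$ according to parity. Let $x\in\Hom(W_\fm,W_\fm(-1))$ be a general element. For $t\in\{0,1\}$ its components give maps
\[ f:W^t\to W^{1-t}(-1),\qquad g:W^{1-t}(1)\to W^t. \]

\begin{definition}
An \emph{obstruction of parity $t$} for $\fm$ is a non-zero class $\gamma\in\Ext^1(W^t,W^t)$ with $f\gamma=0$ and $\gamma g=0$.
\end{definition}

By (\ref{eq serre}), there is no obstruction of parity $t$ if and only if
\begin{equation}\label{eq span}
 \Hom(W^t,W^t(-2))=x\circ\Hom(W^t,W^{1-t}(-1))+\Hom(W^{1-t},W^t(-1))\circ x.
\end{equation}

\begin{proposition}\label{prop no obstruction}
A balanced multisegment has no obstructions.
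\end{proposition}

\begin{proof}
Let $\fm$ be a counterexample with as few segments as possible. After shifting degrees, we may assume that it has an obstruction $\gamma$ of parity $0$. The maps $f,g$ below are those for $t=0$. We regard $\gamma$ as a matrix with entries $\gamma_{\Delta,\Delta'}\in\Ext^1(M_\Delta,M_{\Delta'})$, where $\Delta\prec\Delta'$.

\medskip\noindent
\textbf{Step 1: Extreme segments.}
If $\Delta\in\fm$ is extreme, then $\fm-\Delta$ is balanced. An obstruction with no non-zero entry involving $\Delta$ would be an obstruction for $\fm-\Delta$. So every obstruction, of either parity, involves every extreme segment. Hence all extreme segments have parity $0$, and there is no obstruction of parity $1$. Thus (\ref{eq span}) holds for $t=1$.

\medskip\noindent
\textbf{Step 2: Reduction to rank one.}
We work in $D^b(\mathcal A)$. Form a distinguished triangle
\[ W^1(1)\xrightarrow{\ g\ }W^0\xrightarrow{\ \varphi\ }C\xrightarrow{\ \partial\ }W^1(1)[1]. \]
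Since $\gamma g=0$, we have $\gamma=u\varphi$ for some $u:C\to W^0[1]$. Since $fu\varphi=0$, we have $fu=\theta\partial$ for some $\theta\in\Hom(W^1(1),W^1(-1))$. By (\ref{eq span}) for $t=1$, we can write $\theta=fh+h'g$. Now $g\partial=0$ and $\partial\varphi=0$. So after replacing $u$ by $u-h\partial$ we have
\begin{equation}\label{eq rank one}
 \gamma=u\varphi,\qquad\varphi g=0,\qquad fu=0.
\end{equation}

Decompose $C$ into indecomposable objects. Then $\gamma$ becomes a sum of classes, each satisfying (\ref{eq rank one}). Replacing $\gamma$ by a non-zero term, we may assume that $C$ is indecomposable. Since $\varphi\neq0$, either $C$ or $C[-1]$ lies in $\mathcal A$. Graded duality exchanges these two cases. It sends $[a,b]$ to $[1-b,1-a]$ and preserves the balance condition. So we may assume $C=M_{[a_0,b_0]}$.

\medskip\noindent
\textbf{Step 3: Translation into linear equations.}
By Step 1, the component $\varphi_\Delta$ is non-zero for every minimal $\Delta$, and $u_{\Delta'}$ is non-zero for every maximal $\Delta'$. By (H1), minimal segments have $a\ge a_0$ and $b\ge b_0$. By (H3), maximal segments have $a\le b_0+1$. Every segment is joined by chains to a minimal and to a maximal one, so these three inequalities hold throughout $\fm$. Thus $\fm=\fm_k$ with $k=b_0+1$.

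Let $\Gamma\in\fm$ have parity $1$. It is not minimal, so $[a_0,b_0]\prec\Gamma$. By (H2), $\Hom(M_\Gamma,C(-1))\neq0$. Use the spanning maps, and (\ref{eq serre}) for $u$, to regard all components as scalars. The last two equations in (\ref{eq rank one}) then read
\[ \sum_{\Delta\prec\Gamma}\varphi_\Delta\, g_{\Delta,\Gamma}=0,\qquad\sum_{\Gamma\prec\Delta'}f_{\Gamma,\Delta'}\,u_{\Delta'}=0\qquad\text{for all $\Gamma$ of parity $1$}, \]
where $\Delta$ and $\Delta'$ have parity $0$. The matrices $(g_{\Delta,\Gamma})$ and $(f_{\Gamma,\Delta'})$ are general among matrices with these supports.

\medskip\noindent
\textbf{Step 4: Covering $\fm$ by too few chains.}
Choose $\Delta_*\prec\Delta_*'$ with $\gamma_{\Delta_*,\Delta_*'}\neq0$. Then $\varphi_{\Delta_*}\ne0$ and $u_{\Delta_*'}\ne0$.

The matrix $g$ has maximal rank in a linear space of matrices. So $\varphi g'v=0$ for every $g'$ in that space and every $v\in\ker g$. Each $\Gamma$ is preceded by a minimal $\Delta$, for which $\varphi_\Delta\neq0$. Taking $g'$ to be the elementary matrix at $(\Delta,\Gamma)$ gives $v_\Gamma=0$. Hence the columns of $g$ are independent. They remain so after deleting the row $\Delta_*$, which is a combination of the other rows.

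A non-zero term in a maximal minor now assigns to the segments $\Gamma$ distinct predecessors of parity $0$, none equal to $\Delta_*$. In the same way, $f$ assigns to them distinct successors of parity $0$, none equal to $\Delta_*'$. Together with $\Delta_*\prec\Delta_*'$ we have $2p_1(\fm)+1$ relations, in which each segment occurs at most once on each side. They partition $\fm$ into $p_0(\fm)-p_1(\fm)-1$ chains. So $w(\fm)<p_0(\fm)-p_1(\fm)$, and $\fm$ is not balanced. This is a contradiction.
\end{proof}

\subsection{Irreducible components}

\begin{proposition}\label{prop component}
If $\fm$ has no obstructions, then the closure of $Y_\fm$ is an irreducible component of $Y(W)$.
\end{proposition}

\begin{proof}
Consider the morphism $(\alpha,x)\mapsto(\alpha|_{W^t},x^2|_{W^t})$. It sends $Y_\fm$ to the conormal bundle $T_\fm^t$ of the orbit of $\alpha|_{W^t}$ in $\End^2(W^t)$. By (\ref{eq span}), the differential of $x\mapsto x^2|_{W^t}$ at a general $x$ maps onto the conormal space. So the image of $Y_\fm$ is dense in $T^t_\fm$.

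If $Y_\fm\subset\overline{Y_\fn}$, it follows that $T_\fm^t\subset\overline{T_\fn^t}$ for $t=0,1$. These conormal bundles are irreducible and have the same dimension, so $\fm=\fn$.
\end{proof}

\section{Symplectic systems}\label{s systems}

\subsection{Quiver Hecke algebras}

Let $\bd=(d_i)_{i\in\Z}$ be a dimension vector, and let $\delta_i$ denote the $i$-th unit vector. Let $R_\bd$ be the quiver Hecke algebra of type $A_\infty$ over $\C$. It has idempotents $e(\bi)$ indexed by the words of content $\bd$, and commuting elements $y_1,y_2,\ldots$. Let $\hR_\bd$ be its completion with respect to the grading. We write $e(i,*)$ for the sum of the $e(\bi)$ with $i_1=i$. We use the following results.
\begin{enumerate}
\item[(K1)] \cite{BuK93,BuK99} The Bernstein component containing the representations with support $\sum d_i\rho_i$ is equivalent to the category of modules over an affine Hecke algebra of type A. Its parameter $\bq>1$ is an integer depending only on $\rho$. These equivalences turn Jacquet functors into restriction to parabolic subalgebras.
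\item[(K2)] \cite{BrK09,Ro08} The completion of this Hecke algebra at the corresponding central character is isomorphic to $\hR_\bd$, compatibly with parabolic subalgebras. The $l$-th Bernstein generator corresponds to $\sum_\bi\bq^{i_l}(1-y_l)e(\bi)$.
\end{enumerate}
Thus representations of finite length with support $\sum d_i\rho_i$ are the same as finite-dimensional $\hR_\bd$-modules. We normalize the coordinate $y$ of Section \ref{s prelim} as in (K2). Then $E_iX=e(i,*)X$, with $y=y_1$. By second adjointness, $X\times\rho_i(M)$ corresponds to the module induced from $M\boxtimes X$. Let $L_\fm$ be the simple module corresponding to $\langle\fm\rangle$.

\begin{definition}
A \emph{symplectic system} is a family of finitely generated right $\hR_\bd$-modules $N_\bd$, with $N_0=\C$, such that for all $\bd$ and $i$
\begin{equation}\label{eq system}
 N_{\bd+\delta_i}\,e(i,*)\ \cong\ N_{\bd-\delta_{i+1}}\otimes_{\hR_{\bd-\delta_{i+1}}}e(i+1,*)\hR_\bd
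\end{equation}
as right $\C[[y]]\widehat\otimes\hR_\bd$-modules. Here $y$ acts on the left side as $y_1$, and on the right side through left multiplication by $y_1$ on $e(i+1,*)\hR_\bd$. The right side is zero if $d_{i+1}=0$.
\end{definition}

\begin{lemma}\label{lem padic system}
There is a symplectic system $N^{\mathrm{sp}}$ with $\Phi(X)\cong N_\bd^{\mathrm{sp}}\otimes_{\hR_\bd}X$ for all finite-dimensional $\hR_\bd$-modules $X$.
\end{lemma}

\begin{proof}
Let $\mathfrak z$ be the maximal ideal of the centre, and put $N^{\mathrm{sp}}_\bd=\varprojlim\Phi(\hR_\bd/\mathfrak z^l\hR_\bd)$. The terms are finite-dimensional by Proposition \ref{prop heredity}(1), so the limit is finitely generated. It represents $\Phi$ because $\Phi$ is right exact. The isomorphism (\ref{eq system}) is the limit of the isomorphisms in Lemma \ref{lem basic}.
\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{prop unique}
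For a symplectic system $N$, the dimension of $N_\bd\otimes_{\hR_\bd}L_\fm$ does not depend on $N$.
\end{proposition}

\begin{proof}
\textbf{Step 1: A filtration by matchings.}
By the Mackey theorem, $e(i+1,*)\hR_\bd\, e(\bi)$ has a filtration with one layer for each position $l$ with $i_l=i+1$. The layer is $\C[[y]]\widehat\otimes\hR_{\bd-\delta_{i+1}}e(\bi')$, where $\bi'$ is $\bi$ without its $l$-th letter, and $y_l$ acts on it as $y$. These layers are projective as left modules.

By (\ref{eq system}) and induction, $N_\bd e(\bi)$ therefore has a filtration by $\C[[y_1,y_2,\ldots]]$-submodules. Its layers are indexed by the partitions of the positions into pairs $l<l'$ with $i_{l'}=i_l+1$. The layer attached to such a partition is
\[ \C[[y_1,y_2,\ldots]]/(y_l-y_{l'}:\ (l,l')\text{ is a pair}). \]
If $m_j$ is the number of pairs with $i_l=j$, then $d_j=m_j+m_{j-1}$. So $N_\bd=0$ unless $\bd$ has this form, which we now assume. The $m_j$ are determined by $\bd$.

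\medskip\noindent
\textbf{Step 2: Freeness.}
Let $n=\sum m_j$ and $S=\C[[z_1,\ldots,z_n]]$. Choose integers $j_1,\ldots,j_n$ among which $j$ occurs $m_j$ times. Let $\overline Z\subset S$ be the invariants of $\prod_jS_{m_j}$. The centre $Z$ of $\hR_\bd$ consists of the series that are symmetric in the variables of each residue.

On every layer, $Z$ acts through the same homomorphism $Z\to\overline Z$. It sends a power sum in residue $j$ to the sum of the corresponding power sums in the $z_v$ with $j_v=j$ and with $j_v=j-1$. So it is surjective. Let $I$ be its kernel.

Each layer is free over $\overline Z$, so $N_\bd$ embeds in its localization at $I$. In this localization the layers of $N_\bd e(\bi)$ have pairwise disjoint supports, so the filtration splits and $I$ acts by zero. Hence $N_\bd$ is a free $\overline Z$-module. Put $\mathcal N=N_\bd\otimes_{\overline Z}S$.

\medskip\noindent
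\textbf{Step 3: The fibres in codimension at most one.}
Let $\fp$ be a prime of $S$ of height at most one, and let $K$ be an algebraic closure of its residue field. By (K2), $\mathcal N\otimes_SK$ is a module over the affine Hecke algebra with coefficients in $K$, to which the Zelevinsky classification applies. Write $[a,b]_z$ for the segment $\{\bq^a(1-z),\ldots,\bq^b(1-z)\}$. By Step 1, the dual of $\mathcal N\otimes_SK$ has the same generalized weights, with multiplicities, as
\begin{equation}\label{eq caps}
 \langle[j_1,j_1+1]_{z_1}\rangle\times\cdots\times\langle[j_n,j_n+1]_{z_n}\rangle.
\end{equation}
Characters of simple modules are linearly independent, so the two modules have the same composition factors.

Two of these segments lie on the same line only if the corresponding $z_v-z_{v'}$ lies in $\fp$. This happens for at most one pair. So (\ref{eq caps}) is simple, unless $\fp=(z_v-z_{v'})$ with $j_{v'}-j_v\in\{1,2\}$. In that case it has two composition factors, and they are not isomorphic.

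\medskip\noindent
\textbf{Step 4: The cosocle of a reducible fibre.}
Put $j=j_v$, let $z\in K$ be the common image of $z_v$ and $z_{v'}$, and let $\Pi$ be the product of the other $n-2$ factors of (\ref{eq caps}). We single out one composition factor $B$ of (\ref{eq caps}). It is a quotient of $X\times\langle[i,i]_z\rangle$, with $X$ and $i$ as follows.
\begin{itemize}
\item If $j_{v'}=j+1$, take $B=\Pi\times\langle[j,j+2]_z+[j+1,j+1]_z\rangle$. Then $X=\Pi\times\langle[j,j+2]_z\rangle$ and $i=j+1$.
\item If $j_{v'}=j+2$, take $B=\Pi\times\langle[j,j+1]_z+[j+2,j+3]_z\rangle$. Then $X=\Pi\times\langle[j+1,j+1]_z+[j+2,j+3]_z\rangle$ and $i=j$.
\end{itemize}
In both cases no weight of $X$ starts with $\bq^{i+1}(1-z)$. So $y_1-z$ is invertible on $e(i+1,*)X$. By (\ref{eq system}), tensoring with $N_\bd$ kills $X\times\langle[i,i]_z\rangle$, and hence kills $B$. Thus the dual of $B$ is not a quotient of $\mathcal N\otimes_SK$.

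We conclude that for every $\fp$ of height at most one, $\mathcal N\otimes_SK$ has a simple cosocle. This cosocle occurs with multiplicity one and does not depend on $N$.

\medskip\noindent
\textbf{Step 5: Comparison of lattices.}
Let $\mathcal N'$ come from a second system. By Step 3 with $\fp=0$, we may regard $\mathcal N$ and $\mathcal N'$ as lattices in the same module over the fraction field of $S$.

Let $\fp$ have height one. Rescale so that $\mathcal N_\fp\subset\mathcal N'_\fp$ and $\mathcal N_\fp\not\subset\fp\mathcal N'_\fp$. The image of $\mathcal N\otimes K\to\mathcal N'\otimes K$ is non-zero, so it has the common cosocle as a composition factor. By multiplicity one the image is everything. Nakayama's lemma gives $\mathcal N_\fp=\mathcal N'_\fp$.

So before rescaling $\mathcal N_\fp=\fp^{a_\fp}\mathcal N'_\fp$, with $a_\fp=0$ for almost all $\fp$. The ring $S$ is factorial and both lattices are free, so $\mathcal N\cong\mathcal N'$. Reducing modulo the maximal ideal of $S$ proves the proposition.
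\end{proof}

\section{A geometric symplectic system}\label{s geometric}

\subsection{Sheaves on quiver spaces}

Let $\cX_\bd$ be the stack of graded vector spaces $V$ of dimension $\bd$ with an operator $\xi$ of degree $1$. Its orbits $O_\fm$ are indexed by multisegments, and we write $\IC_\fm$ for their intersection complexes. Overall cohomological shifts will be ignored.

Let $\widetilde\cX$ be the stack of pairs $V\supset V'$, with $V'$ stable under $\xi$, of dimension $\bd$, and with $V/V'$ of dimension $\delta_i$. It has a proper map $\mathsf p$ to $\cX_{\bd+\delta_i}$ and a smooth map $\mathsf q$ to $\cX_\bd$. The functor $\mathsf F_i=\mathsf p_*\mathsf q^*$ has the right adjoint $\mathsf E_i=\mathsf q_*\mathsf p^!$.

Put $\mathcal L_\bi=\mathsf F_{i_1}\mathsf F_{i_2}\cdots\C$ and $\mathcal L=\bigoplus_\bi\mathcal L_\bi$. By \cite{Lu90,Lu91}, $\mathcal L$ is a sum of shifts of the $\IC_\fm$, and all of them occur. Both $\mathsf F_i$ and $\mathsf E_i$ preserve such sums, where locally finite sums are allowed. The stalks and costalks of $\IC_\fm$ lie in degrees of a single parity. We also use:
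\begin{enumerate}
\item[(K3)] \cite{VV11} $R_\bd\cong\Ext^*(\mathcal L,\mathcal L)^{\mathrm{op}}$, compatibly with the $\mathsf F_i$. The $y_l$ are the first Chern classes of the tautological line bundles, up to a common sign.
\end{enumerate}
So $P_\cF=\Ext^*(\mathcal L,\cF)$ is a projective $R_\bd$-module for any such sum $\cF$. The module $P_{\mathsf F_i\cF}$ is induced from $P_\cF$, and adjunction gives $P_{\mathsf E_i\cF}=e(i,*)P_\cF$.

The simple graded quotient of $P_{\IC_\fm}$ is $L_\fm$. Indeed, counting torus-fixed flags shows that the stalk of $\mathcal L$ on $O_\fm$ has the character of $\tz(\fm)$. This character expands unitriangularly, for the closure order, in either labelling of the simple modules. So the two labellings agree.

\subsection{The system}

For $W\in\mathcal A$ put
\[ W^\natural=\C[\xi]\otimes_{\C[\alpha]}W=W\oplus\xi W,\qquad\text{where }\xi^2=\alpha. \]
Then $W_\fm^\natural$ lies in $O_\fm$. Let $\cY_\bd$ be the stack of $W\in\mathcal A$ with $\dim W^\natural=\bd$, and let $\iota:\cY_\bd\to\cX_\bd$ be the map $W\mapsto W^\natural$. Define
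\[ \Phi^{\mathrm{geo}}(\cF)=H^*(\cY_\bd,\iota^!\cF). \]
The right $R_\bd$-module $\Phi^{\mathrm{geo}}(\mathcal L)$ is finitely generated, and $\Phi^{\mathrm{geo}}(\mathcal L)\otimes_{R_\bd}P_\cF=\Phi^{\mathrm{geo}}(\cF)$. Let $N^{\mathrm{geo}}_\bd$ be its completion.

\begin{lemma}\label{lem geo system}
$N^{\mathrm{geo}}$ is a symplectic system.
\end{lemma}

\begin{proof}
We need an isomorphism $\Phi^{\mathrm{geo}}(\mathsf F_i\cF)\cong\Phi^{\mathrm{geo}}(\mathsf E_{i+1}\cF)$ that is natural in $\cF$ and linear in $y$. By base change, the two sides are the cohomology of the $!$-pullback of $\cF$ to two stacks $\mathcal Z_1$ and $\mathcal Z_2$ over $\cX_\bd$.

The stack $\mathcal Z_1$ classifies $W$ together with a submodule $V\subset W^\natural$ of codimension $\delta_i$. Such a $V$ contains $\xi W^\natural$. So $V=W'\oplus\xi W$ for a unique $\alpha$-stable $W'\subset W$ of codimension $\delta_i$.

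The stack $\mathcal Z_2$ classifies $W'$ together with an extension $V$ of a line in degree $i+1$ by $W'^\natural$.

Sending $W'\subset W$ to $W'^\natural\subset W'\oplus\xi W$ defines a map $\mathcal Z_1\to\mathcal Z_2$ over $\cX_\bd$. Multiplication by $\xi$ identifies the two tautological lines. For fixed $W'$ and a fixed line, the two stacks of extensions are given by the two-term complexes
\[ W'_i\xrightarrow{\ \alpha\ }W'_{i+2}\qquad\text{and}\qquad W'_{i+1}\oplus\xi W'_i\xrightarrow{\ \xi\ }\xi W'_{i+1}\oplus W'_{i+2}. \]
Our map is induced by the inclusion of the first complex in the second, which is a quasi-isomorphism. So $\mathcal Z_1\cong\mathcal Z_2$.
\end{proof}

\subsection{Linear forms from irreducible components}

\begin{proposition}\label{prop microlocal}
If $\overline{Y_\fm}$ is an irreducible component of $Y(W)$, then $N_\bd^{\mathrm{geo}}\otimes_{\hR_\bd}L_\fm\neq0$.
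\end{proposition}

\begin{proof}
The space in question is the quotient of $\Phi^{\mathrm{geo}}(\IC_\fm)$ by the images of all morphisms $\IC_\fn\to\IC_\fm[l]$ with $l>0$. We construct a non-zero map from $\Phi^{\mathrm{geo}}(\IC_\fm)$ that kills these images.

\medskip\noindent
\textbf{Step 1: A slice.}
Let $V=W\oplus eW$, where $e$ is a symbol of degree $1$. Let $\cS$ be the affine space of operators on $V$ of the form
\[ \xi(w)=ew,\qquad\xi(ew)=\alpha w+e\,cw\qquad(\alpha\in\End^2(W),\ c\in\End^1(W)). \]
Let $\jmath:\cS_0\hookrightarrow\cS$ be the subspace $c=0$. The group $G_W$ of graded automorphisms of $W$ acts on both, and $\cY_\bd=[\cS_0/G_W]$.

The tangent space of $\cS$ consists of the maps of degree $1$ that vanish on $W$. If $h\in\End^0(V)$ vanishes on $W$, then $[h,\xi]w=h(ew)$, which is arbitrary. So $\cS$ is transversal to all orbits. Hence the restrictions $\IC_\fn|_\cS$ are perverse up to a common shift, and
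\[ \Phi^{\mathrm{geo}}(\cF)=H^*_{G_W}(\cS_0,\jmath^!(\cF|_\cS)). \]

Next we compute, at a point $(\alpha,0)$, the tangent space to the intersection of its orbit with $\cS$. The condition $[h,\xi]|_W=0$ means that $h(w)=h_0w+e\,vw$ and $h(ew)=e\,h_0w+\alpha vw$, with $h_0\in\End^0(W)$ and $v\in\End^{-1}(W)$. Then $[h,\xi](ew)=[h_0,\alpha]w+e[v,\alpha]w$. So the tangent space is
\begin{equation}\label{eq tangent}
 [\End^0(W),\alpha]\ \oplus\ [\End^{-1}(W),\alpha].
\end{equation}
Identify the conormal bundle $T^*_{\cS_0}\cS$ with $\End^2(W)\times\End^{-1}(W)$ by the trace form. A covector $(\alpha,x)$ annihilates (\ref{eq tangent}) exactly when $(\alpha,x)\in Y(W)$.

\medskip\noindent
\textbf{Step 2: Microlocalization.}
Let $\mu(\cF)$ be the microlocalization of $\cF|_\cS$ along $\cS_0$. It is a complex on $T^*_{\cS_0}\cS$. We use three of its properties \cite[Theorem 4.3.2, Corollary 5.4.10, Section 10.3]{KS90}:
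\begin{itemize}
\item its cohomology is $H^*(\cS_0,\jmath^!(\cF|_\cS))$, and the same holds over open subsets of $\cS_0$;
\item its support lies in the singular support of $\cF|_\cS$;
\item it is perverse, up to a fixed shift, when $\cF|_\cS$ is perverse.
\end{itemize}
By Step 1, each $\mu(\IC_\fn)$ is supported on $Y(W)$. Let $o$ be a general point of $Y_\fm$. Since $\overline{Y_\fm}$ is a component of $Y(W)$, the stalks $\mu(\IC_\fn)_o$ are all concentrated in one degree, independent of $\fn$. So a morphism $\IC_\fn\to\IC_\fm[l]$ with $l>0$ induces zero on the cohomology of these stalks.

Forgetting equivariance and passing to the stalk gives a map $\Phi^{\mathrm{geo}}(\cF)\to H^*(\mu(\cF)_o)$, natural in $\cF$. For $\cF=\IC_\fm$ it kills the required images.

\medskip\noindent
\textbf{Step 3: Non-vanishing.}
Let $U$ be the complement of $\overline{O_\fm}\setminus O_\fm$. On $\cS\cap U$, the complex $\IC_\fm$ is the constant sheaf on the closed submanifold $\Sigma=O_\fm\cap\cS$. The intersection $\Sigma\cap\cS_0$ is the $G_W$-orbit $O$ of $W_\fm$, and it is clean by (\ref{eq tangent}).

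So over $\cS_0\cap U$, the complex $\mu(\IC_\fm)$ is the constant sheaf on the bundle of covectors annihilating the tangent spaces of $\Sigma$. This bundle is $Y_\fm$. Hence
\[ H^*_{G_W}(\cS_0\cap U,\jmath^!\IC_\fm)=H^*_{G_W}(O), \]
and the class $1$ has non-zero image in the stalk at $o$.

It remains to extend this class to $\cS_0$. There are finitely many $G_W$-orbits in $\cS_0$. Their stabilizers are connected, so their equivariant cohomology is even. The costalks of $\IC_\fm$ lie in degrees of one parity. Therefore the long exact sequences of the orbit stratification break into short exact sequences, and restriction from $\cS_0$ to $\cS_0\cap U$ is surjective.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}

Theorem \ref{thm necessity} gives (1)$\Rightarrow$(2). Propositions \ref{prop no obstruction} and \ref{prop component} give (2)$\Rightarrow$(3). If (3) holds, then Lemmas \ref{lem padic system} and \ref{lem geo system} and Propositions \ref{prop unique} and \ref{prop microlocal} give
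\[ \dim\Phi(\langle\fm\rangle)=\dim N^{\mathrm{sp}}_\bd\otimes L_\fm=\dim N^{\mathrm{geo}}_\bd\otimes L_\fm>0, \]
which is (1). \qed

\section{Langlands parameters}\label{s langlands}

Recall that $\langle\fm\rangle\cong\St(\fm^\#)$, where $\fm^\#$ is the graded Jordan type of a general operator of degree $-1$ commuting with a point $\xi$ of $O_\fm$ \cite{MW86,Au95}.

\begin{lemma}\label{lem image}
Let $(\alpha,x)$ be a general point of an irreducible component of $Y(W)$, and let $I$ be the image of $x$. Then $(\alpha|_I,x|_I)$ is a general point of an irreducible component of $Y(I)$.
\end{lemma}

\begin{proof}
Fix the graded space $I$. Let $\widetilde Y$ be the variety of triples $(\alpha,j,s)$, where $j:I\to W$ is injective of degree $0$, $s:W\to I$ is surjective of degree $-1$, and $(\alpha,js)\in Y(W)$. It is a principal bundle over the locus in $Y(W)$ where the image of $x$ has the graded dimension of $I$. It maps to $Y(I)$ by $(\alpha,j,s)\mapsto(\alpha|_I,sj)$.

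This map is smooth. Given $(\alpha_I,x_I)\in Y(I)$, first choose $j$. Then choose $s$ with $sj=x_I$, which ranges over an open subset of an affine space. Finally choose $\alpha$ with $\alpha j=j\alpha_I$ and $s\alpha=\alpha_Is$. These two conditions are compatible, and their solutions form a torsor under the maps $W/j(I)\to\ker s$ of degree $2$.

The general points of the given component form an irreducible open subset of $Y(W)$. By smoothness, they give an irreducible open subset of $Y(I)$.
\end{proof}

\begin{theorem}\label{thm speh}
Suppose $\langle\fm\rangle$ is distinguished, and let $\fn$ be the graded Jordan type of $x$ for a general point $(\alpha,x)$ of $Y_\fm$. Then $\fm^\#=\fn+\nu\fn$.
\end{theorem}

\begin{proof}
We use induction on $\dim W$. The operators of degree $-1$ on $W_\fm^\natural$ that commute with $\xi$ are the $x+\xi x_1$, where $x$ and $x_1$ commute with $\alpha$ and have degrees $-1$ and $-2$. The operator $x^\natural$, given by $x_1=0$, has type $\fn+\nu\fn$. A graded Jordan type is determined by the ranks of all powers in all degrees. So it suffices to show that the ranks for a general operator $X=x+\xi x_1$ are at most those for a general $x^\natural$.

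By Theorem \ref{thm main} and Proposition \ref{prop no obstruction}, the equality (\ref{eq span}) holds for both parities. Consider the map
\[ (v,x,v')\mapsto(1+\xi v)\,x^\natural\,(1+\xi v'), \]
where $v,x,v'$ have degree $-1$ and commute with $\alpha$. By (\ref{eq span}), its differential at $(0,x,0)$ is surjective for general $x$. Hence a general $X$ is conjugate to $x^\natural h$, with $x$ general and $h$ an automorphism of $W_\fm^\natural$.

The image of $x^\natural h$ is $I^\natural$, where $I$ is the image of $x$. So $X$ and $x^\natural$ have the same rank in each degree. The restriction of $x^\natural h$ to $I^\natural$ has degree $-1$ and commutes with $\xi$. By Lemma \ref{lem image} and Theorem \ref{thm main}, the induction hypothesis applies to $I$. It shows that the powers of this restriction have ranks at most those of $(x|_I)^\natural$. This gives the required bound for all higher powers of $X$.
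\end{proof}

\section{Examples}\label{s examples}

\subsection{Ladder representations}

If $\fm$ is an even ladder, then each $\fm_k$ is a chain, and its non-empty convex subsets are intervals of width one. So $\langle\fm\rangle$ is distinguished if and only if any two consecutive segments that are linked have opposite parities. This recovers the symplectic case of the classification in \cite{MOS17}.

\subsection{Linked segments of opposite parities}

Let $\fm$ be even, and suppose that no two linked segments have the same parity. Then each parity class is an antichain, so $p_t(\fc)\le w(\fc)$ for all $\fc$. Hence $\langle\fm\rangle$ is distinguished. An example that is not a ladder is
\[ \fm=[0,7]+[2,5]+[3,10]+[5,8]. \]

\subsection{A condition on multiplicities}

Let $\fm=r[0,1]+s[1,2]+t[2,3]$, so that $\fm=\fm_2$. A convex subset with $r'\ge1$ copies of $[0,1]$ and $t'\ge1$ copies of $[2,3]$ contains all $s$ copies of $[1,2]$, and its width is $\max(r',s,t')$. The other convex subsets impose no condition. It follows that
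\[ \langle\fm\rangle\text{ is distinguished}\quad\Longleftrightarrow\quad s\ge\min(r,t). \]
In particular $\langle[0,1]+[1,2]+[2,3]\rangle$ is distinguished, whereas $\langle2[0,1]+[1,2]+2[2,3]\rangle$ is not.

\begin{thebibliography}{MOS17}
\bibitem[AJS94]{AJS94} H.~H. Andersen, J.~C. Jantzen and W. Soergel, Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$, Ast\'erisque 220 (1994).
\bibitem[Au95]{Au95} A.-M. Aubert, Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique, Trans. Amer. Math. Soc. 347 (1995); erratum, 348 (1996).
\bibitem[BSV24]{BSV24} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, Relative Langlands duality, arXiv:2409.04677.
\bibitem[BrK09]{BrK09} J. Brundan and A. Kleshchev, Blocks of cyclotomic Hecke algebras and Khovanov-Lauda algebras, Invent. Math. 178 (2009).
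\bibitem[BuK93]{BuK93} C.~J. Bushnell and P.~C. Kutzko, The admissible dual of $\GL(N)$ via compact open subgroups, Ann. of Math. Studies 129, Princeton Univ. Press, 1993.
\bibitem[BuK99]{BuK99} C.~J. Bushnell and P.~C. Kutzko, Semisimple types in $\GL_n$, Compositio Math. 119 (1999).
\bibitem[Ch22]{Ch22} K.~Y. Chan, Quotient branching law for $p$-adic $(\GL_{n+1},\GL_n)$ I: generalized Gan-Gross-Prasad relevant pairs, arXiv:2212.05919.
\bibitem[Ch25]{Ch25} K.~Y. Chan, Construction of simple quotients of Bernstein-Zelevinsky derivatives and highest derivative multisegments I: reduction to combinatorics, Trans. Amer. Math. Soc. Ser. B (2025).
\bibitem[DF15]{DF15} H. Derksen and J. Fei, General presentations of algebras, Adv. Math. 278 (2015).
\bibitem[Gu20]{Gu20} M. Gurevich, Decomposition rules for the ring of representations of non-Archimedean $\GL_n$, Int. Math. Res. Not. (2020).
\bibitem[HR90]{HR90} M.~J. Heumos and S. Rallis, Symplectic-Whittaker models for $\GL_n$, Pacific J. Math. 146 (1990).
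\bibitem[Ja07]{Ja07} C. Jantzen, Jacquet modules of $p$-adic general linear groups, Represent. Theory 11 (2007).
\bibitem[KS90]{KS90} M. Kashiwara and P. Schapira, Sheaves on manifolds, Grundlehren Math. Wiss. 292, Springer, 1990.
\bibitem[KL12]{KL12} A. Kret and E. Lapid, Jacquet modules of ladder representations, C. R. Math. Acad. Sci. Paris 350 (2012).
\bibitem[LM16]{LM16} E. Lapid and A. M\'inguez, On parabolic induction on inner forms of the general linear group over a non-archimedean local field, Selecta Math. 22 (2016).
\bibitem[Lu90]{Lu90} G. Lusztig, Canonical bases arising from quantized enveloping algebras, J. Amer. Math. Soc. 3 (1990).
\bibitem[Lu91]{Lu91} G. Lusztig, Quivers, perverse sheaves, and quantized enveloping algebras, J. Amer. Math. Soc. 4 (1991).
\bibitem[Mi09]{Mi09} A. M\'inguez, Sur l'irr\'eductibilit\'e d'une induite parabolique, J. Reine Angew. Math. 629 (2009).
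\bibitem[Mit14]{Mit14} A. Mitra, On representations of $\GL_{2n}(F)$ with a symplectic period, Pacific J. Math. 268 (2014).
\bibitem[MOS17]{MOS17} A. Mitra, O. Offen and E. Sayag, Klyachko models for ladder representations, Doc. Math. 22 (2017).
\bibitem[MW86]{MW86} C. M\oe glin and J.-L. Waldspurger, Sur l'involution de Zelevinski, J. Reine Angew. Math. 372 (1986).
\bibitem[Of06]{Of06} O. Offen, Residual spectrum of $\GL_{2n}$ distinguished by the symplectic group, Duke Math. J. 134 (2006).
\bibitem[Of17]{Of17} O. Offen, On parabolic induction associated with a $p$-adic symmetric space, J. Number Theory 170 (2017).
\bibitem[OS07]{OS07} O. Offen and E. Sayag, On unitary representations of $\GL_{2n}$ distinguished by the symplectic group, J. Number Theory 125 (2007).
\bibitem[OS08]{OS08} O. Offen and E. Sayag, Uniqueness and disjointness of Klyachko models, J. Funct. Anal. 254 (2008).
\bibitem[Ri76]{Ri76} K. Ribet, A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$, Invent. Math. 34 (1976).
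\bibitem[Ro08]{Ro08} R. Rouquier, 2-Kac-Moody algebras, arXiv:0812.5023.
\bibitem[Sh]{Sh} G. Shtotland, Relative Kazhdan-Lusztig isomorphism for $\GL_{2n}/\Sp_{2n}$, preprint.
\bibitem[VV11]{VV11} M. Varagnolo and E. Vasserot, Canonical bases and KLR-algebras, J. Reine Angew. Math. 659 (2011).
\bibitem[Ze80]{Ze80} A. Zelevinsky, Induced representations of reductive $p$-adic groups II, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\bibitem[Ze81]{Ze81} A. Zelevinsky, The $p$-adic analogue of the Kazhdan-Lusztig conjecture, Funct. Anal. Appl. 15 (1981).
\end{thebibliography}
\end{document}
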